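\documentclass[reqno,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Fixed points in cones, tracial weights and the growth of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any locally compact group of exponential growth we construct a measure on infinite paths whose distribution at time $n$ is exponentially spread out. Using the potential of this measure we prove that a locally compact group has Monod's fixed-point property for cones if and only if it has subexponential growth. We also show that every finitely generated group of exponential growth acts on an AF-algebra which has a tracial weight with bounded orbit but no non-zero invariant tracial weight. A related argument shows that the product of a supramenable group and a group of subexponential growth is supramenable.
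\end{abstract}

\maketitle

\section*{Introduction}
Many invariant objects in analysis cannot be normalised. Infinite regular measures, positive functionals on spaces of unbounded functions and tracial weights on non-unital C$^{*}$-algebras all form cones rather than compact convex sets, and amenability of the acting group is not enough to produce a fixed point in such a cone. It is therefore natural to ask which groups always have one.

The first results on this problem are due to Rosenblatt \cite{Ros}, who introduced supramenable groups, and to Jenkins \cite{J}, who proved a fixed point theorem under a growth condition. The general notion is the \emph{fixed-point property for cones} of Monod \cite{M}, see Definition \ref{deffpc}. Monod proved for discrete groups that
$$
\text{subexponential growth} \ \Longrightarrow \ \text{fixed-point property for cones} \ \Longrightarrow \ \text{supramenability} \; ,
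$$
and R{\o}rdam showed that the property in the middle governs the existence of invariant traces on non-unital C$^{*}$-algebras \cite{Ror}. Both papers leave the following question open.

\bigskip

\noindent\emph{Question: Does every group with the fixed-point property for cones have subexponential growth?}

\bigskip

\noindent The answer is positive in any class of groups where exponential growth forces a free subsemigroup, such as the elementary amenable groups \cite{Chou}, because such a semigroup is a paradoxical set. We know of no earlier result that applies to an arbitrary amenable group of exponential growth.

\bigskip

In this paper we answer the question affirmatively for all locally compact groups, see Theorem \ref{thmmain}. Our approach has a parallel in Christensen's analysis of tracial weights on topological graph algebras \cite[Sections 2 and 3]{C}. There, tracial weights are replaced by regular measures on a space of paths. These measures split into a \emph{boundary} part, carried by finite paths, and a \emph{harmonic} part, carried by infinite paths. A boundary measure is a potential, that is, a sum over paths, and it is regular exactly when a summability condition holds.

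We work with measures on the geodesics of a Cayley graph. When the relevant sum diverges, normalised boundary measures converge to a harmonic measure, and the homogeneity of the graph forces this measure to decay exponentially (Proposition \ref{propharm}). For finitely generated groups this step is essentially a theorem of Lyons \cite{L}, see Remark \ref{remlyons}. The decay makes a weighted potential of the harmonic measure summable, uniformly over the group. The new observation is that this potential can replace the paradoxical set: it generates a cone without non-zero fixed points (Proposition \ref{propcone}).

\bigskip

We then obtain three further characterisations of subexponential growth for a finitely generated group:
\begin{itemize}
\item[-] Every non-zero bounded positive function has the translate property (Corollary \ref{cortranslate}).
\item[-] For actions on C$^{*}$-algebras with a full projection, a tracial weight with bounded orbit yields an invariant tracial weight (Theorem \ref{thmtrace}).
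\item[-] The only KMS spectra are the four found by Christensen and Vaes \cite{CV} (Theorem \ref{thmtrace}).
\end{itemize}
We do not decide Rosenblatt's question whether a supramenable group can have exponential growth. In the last section we identify the extra property of the harmonic measure that a negative answer requires. This settles his question on direct products of supramenable groups in the case where one factor has subexponential growth (Corollary \ref{corproduct}).

\section{Preliminaries}

\subsection{Growth}
Let $G$ be a locally compact Hausdorff group with left Haar measure $m$. We normalise the modular function $\Delta$ by
$$
\int_{G} k(ts^{-1}) \dd m(t)=\Delta(s)\int_{G} k \dd m \quad \text{ for $k\in C_{c}(G)$.}
$$
We say that $G$ has \emph{subexponential growth} if $m(Q^{n})^{1/n}\to 1$ for every compact neighbourhood $Q$ of the unit $e$, and that it has \emph{exponential growth} otherwise. Thus a discrete group has subexponential growth when all its finitely generated subgroups do.

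Suppose that $G$ is an infinite discrete group generated by a finite symmetric set $S\not\ni e$. We write $|x|$ for the word length, $d(x,y)=|x^{-1}y|$ for the word metric and
$$
\omega(S)=\lim_{n\to\infty} \#\{x \; | \; |x|\leq n\}^{1/n}
$$
for the growth rate. The sizes of the spheres are submultiplicative and have the same growth rate, so
\begin{equation}\label{eqsphere}
\#\{x \; | \; |x|= n\}\geq \omega(S)^{n} \quad \text{ for all $n$.}
\end{equation}

A regular measure $\mu$ on $G$ is \emph{translation bounded} if $\sup_{g}\mu(gB)<\infty$ for every compact $B\subseteq G$. By a covering argument it suffices that $\sup_{g}\mu(gU)<\infty$ for one non-empty open set $U$.

\subsection{Cones}
Let $E$ be a real Hausdorff locally convex space with dual $E'$. By a \emph{cone} we mean a convex cone $C\subseteq E$ with $C\cap(-C)=\{0\}$. It is \emph{weakly complete} if every weakly Cauchy net in $C$ converges weakly in $C$. For $\eta,\eta'\in E'$ we write $\eta\leq\eta'$ when the inequality holds on $C$.

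A \emph{representation} of $G$ on $C$ is an action of $G$ on $E$ by continuous linear maps which preserves $C$ and has continuous orbit maps. It is \emph{locally bounded} if some non-zero vector of $C$ has a bounded orbit. It is of \emph{cobounded type} if there is an $\ell\in E'$ such that every $\eta\in E'$ satisfies $\pm\eta\leq \sum_{i=1}^{r} g_{i}\ell$ for some $g_{1},\dots,g_{r}\in G$.

\begin{defn}[\cite{M}]\label{deffpc}
The group $G$ has the \emph{fixed-point property for cones} if every locally bounded representation of cobounded type on a weakly complete cone has a non-zero fixed point in the cone.
\end{defn}

For discrete groups the continuity of the orbit maps is automatic.

\subsection{Tracial weights and KMS spectra}
As in \cite{C}, a \emph{tracial weight} on a C$^{*}$-algebra $A$ is a densely defined lower semi-continuous weight $\tau$ with $\tau(a^{*}a)=\tau(aa^{*})$ for all $a \in A$. Restriction identifies the tracial weights with the positive tracial functionals on the Pedersen ideal of $A$, which is the smallest dense ideal and contains all projections \cite[Section 5.6]{Ped}.

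Let a discrete group $G$ act from the right on a compact metrisable space $X$. A \emph{cocycle} is a continuous map $c:X\times G\to\R$ with $c(x,st)=c(x,s)+c(xs,t)$. A probability measure $\eta$ on $X$ is \emph{$\beta$-conformal} if
\begin{equation}\label{eqconformal}
\int_{X}\varphi(xt)e^{\beta c(x,t)}\dd\eta(x)=\int_{X}\varphi\dd\eta \quad \text{ for all $\varphi\in C(X)$ and $t\in G$.}
\end{equation}
The set of $\beta \in \R$ for which such a measure exists is the \emph{KMS spectrum} of $c$. It is the set of inverse temperatures of the KMS states for the flow which $c$ induces on $C(X)\rtimes_{r}G$, see \cite{CV}.

\begin{thm}[\cite{CV}]\label{thmCV}
If $G$ is finitely generated and has subexponential growth, then the KMS spectrum of a cocycle over a free action is one of the sets $\{0\}$, $[0,\infty)$, $(-\infty,0]$ and $\R$.
\end{thm}

\section{Boundary measures and harmonic measures}
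Borrowing the terminology of \cite{C}, we speak of boundary measures when the paths are finite and of harmonic measures when they are infinite. We begin with boundary measures on a graph.

Let $\Gamma$ be a connected graph with path metric $d$ in which all degrees are at most $D$, where $D\geq 2$. For $z\in(0,1)$ and $N\in\N$ put
$$
P_{N}(x)=\sum_{v \,:\, d(x,v)\leq N} z^{d(x,v)} \quad \text{ and } \quad P_{N}=\max_{x}P_{N}(x) \; .
$$
The maximum exists because $P_{N}(x)$ takes only finitely many values.

\begin{lemma}\label{lemboundary}
For each $N$ there is a vertex $o$ and a finitely supported probability measure $\mathbb{P}$ on the geodesics $(x_{0},\dots,x_{l})$ with $x_{0}=o$ such that
$$
\mathbb{P}(l<n)\leq D^{n}/P_{N} \quad \text{ and } \quad \mathbb{P}(l\geq n \text{ and } x_{n}=x)\leq z^{n}
$$
for all $n \geq 0$ and all vertices $x$.
\end{lemma}

\begin{proof}
Pick $o$ with $P_{N}(o)=P_{N}$. For each $v$ with $d(o,v)\leq N$ choose one geodesic from $o$ to $v$, and give it the mass $z^{d(o,v)}/P_{N}$. At most $D^{n}$ vertices satisfy $d(o,v)<n$, which gives the first inequality. If the geodesic to $v$ has $x_{n}=x$, then $d(o,v)=n+d(x,v)$ and $d(x,v)\leq N$. These geodesics therefore have total mass at most $z^{n}P_{N}(x)/P_{N}\leq z^{n}$.
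\end{proof}

We describe a path in $G$ by its increments. For a compact set $K\subseteq G$ let $s_{1},s_{2},\dots$ be the coordinate maps on $K^{\N}$, and put $\gamma_{0}=e$ and $\gamma_{n}=s_{1}\cdots s_{n}$.

\begin{prop}\label{propharm}
Let $G$ be a locally compact group of exponential growth.
\begin{enumerate}
\item\label{harm1} There are a compact set $K \subseteq G$, an open neighbourhood $U$ of $e$, a number $z\in (0,1)$ and a regular probability measure $\nu$ on $K^{\N}$ such that
$$
\nu(\gamma_{n}\in gU)\leq z^{n} \quad \text{ for all $g\in G$ and $n\geq 0$.}
$$
\item\label{harm2} If $G$ is discrete with finite symmetric generating set $S \not\ni e$, one can take $K=S$, $U=\{e\}$ and $z=\omega(S)^{-1}$, and arrange that $|\gamma_{n}|=n$ almost surely for all $n$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a compact symmetric neighbourhood $Q$ of $e$ and a $z\in(0,1)$ such that the sequence $z^{n}m(Q^{n})$ is unbounded. Let $U\subseteq Q$ be an open symmetric neighbourhood of $e$, and let $\Lambda$ be a maximal subset of $H=\bigcup_{n}Q^{n}$ for which the sets $xU$, $x\in\Lambda$, are pairwise disjoint. By maximality $H=\Lambda Q^{2}$. Since $U$ is symmetric, each set $gU$ with $g \in G$ contains at most one point of $\Lambda$.

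Put $K=Q^{5}$ and join distinct $x,y\in\Lambda$ by an edge when $x^{-1}y\in K$. For the neighbours $y$ of $x$ the sets $yU$ are disjoint subsets of $xQ^{6}$, so the degrees are bounded.

Let $x \in \Lambda$ and $q_{1},\dots,q_{n}\in Q$. Put $y_{0}=x$ and choose $y_{i}\in\Lambda$ with $xq_{1}\cdots q_{i}\in y_{i}Q^{2}$. Then $y_{i}^{-1}y_{i+1}\in K$. It follows that the graph is connected, and that $xQ^{n}$ is covered by the sets $yQ^{2}$ with $y$ at distance at most $n$ from $x$. Hence $P_{N}\geq z^{N}m(Q^{N})/m(Q^{2})$. As $P_{N}$ increases with $N$, we get $P_{N}\to\infty$.

Let $\nu_{N}$ be the image in $K^{\N}$ of the measure from Lemma \ref{lemboundary} under the map
$$
(x_{0},\dots,x_{l})\mapsto (x_{0}^{-1}x_{1},\dots,x_{l-1}^{-1}x_{l},e,e,\dots) \; .
$$
When $l\geq n$, the condition $\gamma_{n}\in gU$ says that $x_{n}\in ogU$, and this leaves at most one possibility for $x_{n}$. Therefore
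$$
\nu_{N}(\gamma_{n}\in gU)\leq z^{n}+D^{n}/P_{N} \; .
$$
Let $\nu$ be a weak$^{*}$ cluster point of $(\nu_{N})$. The set $\{\gamma_{n}\in gU\}$ is open, so \eqref{harm1} follows.

For \eqref{harm2} apply the same argument to the Cayley graph, with $K=S\cup\{e\}$ and $z=\omega(S)^{-1}$. Here $P_{N}\geq N+1$ by \eqref{eqsphere}. The set $\{|\gamma_{n}|=n\}$ is clopen and its $\nu_{N}$-measure tends to $1$, so it has full $\nu$-measure. In particular $\nu$ is concentrated on $S^{\N}$.
\end{proof}

\begin{remark}\label{remlyons}
Lyons \cite{L} deduced from a theorem of Furstenberg \cite{F} that the tree of lexicographically minimal geodesics in a Cayley graph has branching number $\omega(S)$, and \eqref{harm2} is a version of this result. Normalising a divergent series so that the mass escapes to infinity is the device of Patterson \cite{Pat}. Choosing the root where $P_{N}(x)$ is largest is what lets the proof work without a Cayley graph.
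\end{remark}

\section{Potentials of harmonic measures}
We now sum the distributions of a harmonic measure over time. The result is a measure which can be moved a bounded distance into a proper fraction of itself.

\begin{defn}\label{defcompress}
A non-zero translation bounded measure $\mu$ on $G$ is \emph{compressible} if there are a compact set $K \subseteq G$, a regular measure $\Pi$ on $G\times K$ and a $\kappa\in(0,1]$ such that
\begin{enumerate}
\item[(a)] the image of $\Pi$ under $(y,s)\mapsto y$ is $\mu$,
\item[(b)] the image of $\Pi$ under $(y,s)\mapsto ys$ is at most $\kappa\mu$, and
\item[(c)] $\kappa\cdot\max_{s\in K}\Delta(s)<1$.
\end{enumerate}
\end{defn}

\begin{prop}\label{propcompress}
Every locally compact group of exponential growth carries a compressible measure.
\end{prop}

\begin{proof}
Assume first that $G$ is unimodular. Take $K$, $U$, $z$ and $\nu$ from Proposition \ref{propharm} and fix $\lambda$ with $1<\lambda<z^{-1}$. Put
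$$
\mu=\sum_{n=0}^{\infty}\lambda^{n}(\gamma_{n})_{*}\nu \quad \text{ and } \quad \Pi=\sum_{n=0}^{\infty}\lambda^{n}(\gamma_{n},s_{n+1})_{*}\nu \; .
$$
Then $\mu(gU)\leq\sum_{n}(\lambda z)^{n}<\infty$ for all $g$, so both measures are regular and $\mu$ is translation bounded. Condition (a) is clear. The image in (b) is $\lambda^{-1}(\mu-\delta_{e})$, so we can take $\kappa=\lambda^{-1}$.

If $G$ is not unimodular, pick $a\in G$ with $\Delta(a)<1$ and put
$$
K=\{a\} \; , \quad \kappa=1 \; , \quad \mu=\sum_{n\geq0}\delta_{a^{n}} \; , \quad \Pi=\sum_{n\geq 0}\delta_{(a^{n},a)} \; .
$$
If $B$ is compact and $a^{n}\in gB$, then $\Delta(a)^{n}\in\Delta(g)\Delta(B)$. The number of such $n$ is bounded independently of $g$, so $\mu$ is translation bounded. Conditions (a)--(c) are immediate.
\end{proof}

\begin{prop}\label{propcone}
If $G$ carries a compressible measure $\mu$, then $G$ does not have the fixed-point property for cones.
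\end{prop}

\begin{proof}
For a real $k\in C_{c}(G)$ and a measure $\mu'$ with $0\leq\mu'\leq\mu$, define the bounded function
$$
(k\star\mu')(g)=\int_{G}k(g^{-1}y)\dd\mu'(y) \; .
$$
Let $V$ be the real span of these functions. Writing $(R_{t}\varphi)(g)=\varphi(gt)$ and $(L_{t}k)(y)=k(t^{-1}y)$, we have
\begin{equation}\label{eqequivariant}
R_{t}(k\star\mu')=(L_{t}k)\star\mu' \; ,
\end{equation}
so $G$ acts on $V$. Let $C$ be the set of linear functionals on $V$ which are non-negative on non-negative functions. Give $E=C-C$ the topology of pointwise convergence and the action $tI=I\circ R_{t^{-1}}$. The point evaluations lie in $C$ and separate $V$, so $E'=V$ with its pointwise order.

\bigskip

\emph{Claim: This is a locally bounded representation of cobounded type on a weakly complete cone.} The space $V$ is spanned by non-negative functions, so $C\cap(-C)=\{0\}$. A pointwise limit of positive functionals is a positive functional, so $C$ is weakly complete.

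If $t\to t_{0}$, then $L_{t}k\to L_{t_{0}}k$ uniformly, with supports eventually in a fixed compact set. By \eqref{eqequivariant} there is a non-negative $k_{1} \in C_{c}(G)$ with
$$
|R_{t}(k\star\mu')-R_{t_{0}}(k\star\mu')|\leq\varepsilon(t)\, (k_{1}\star\mu)
$$
for $t$ near $t_{0}$, where $\varepsilon(t)\to0$. Hence the orbit maps are continuous.

Evaluation at $e$ is non-zero on $V$, and its orbit is bounded because $V$ consists of bounded functions. Finally, fix a non-zero $k_{0}\geq0$ in $C_{c}(G)$. For each $k$ the function $|k|$ is dominated by a finite sum of left translates of $k_{0}$. Every element of $V$ is therefore dominated in absolute value by a finite sum of translates of $k_{0}\star\mu$. This proves the claim.

\bigskip

Suppose that $I\in C$ is a non-zero fixed point. For $0\leq\mu'\leq\mu$ the map $k\mapsto I(k\star\mu')$ is a positive functional on $C_{c}(G)$, and it is left invariant by \eqref{eqequivariant}. By uniqueness of Haar measure there is a number $J(\mu')\geq0$ with
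$$
I(k\star\mu')=J(\mu')\int_{G}k\dd m \quad \text{ for all $k\in C_{c}(G)$.}
$$
The map $J$ is monotone, additive and positively homogeneous on the measures below $\mu$. Since $I\neq0$, we have $0<J(\mu)<\infty$.

Let $K$, $\Pi$ and $\kappa$ be as in Definition \ref{defcompress}, let $\varepsilon>0$, and fix $k\geq0$ in $C_{c}(G)$ with integral $1$. By uniform continuity there are a $k'\in C_{c}(G)$ with integral at most $1+\varepsilon$ and a neighbourhood $W$ of $e$ such that
$$
k(y)\leq k'(yw) \quad \text{ for all $y\in G$ and $w\in W$.}
$$
Partition $K$ into finitely many Borel sets $K_{j}\subseteq Wt_{j}$ with $t_{j}\in K$, and put $k_{j}(y)=k'(yt_{j}^{-1})$. Then $k(y)\leq k_{j}(ys)$ for $s\in K_{j}$, and $\int k_{j}\dd m\leq(1+\varepsilon)\Delta(t_{j})$.

Let $\mu_{j}$ and $\mu_{j}'$ be the images of $\Pi|_{G\times K_{j}}$ under $(y,s)\mapsto y$ and $(y,s)\mapsto ys$ respectively. Integrating the inequality $k(g^{-1}y)\leq k_{j}(g^{-1}ys)$ over $G \times K_{j}$ gives $k\star\mu_{j}\leq k_{j}\star\mu_{j}'$, and hence
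$$
J(\mu_{j})\leq(1+\varepsilon)\Delta(t_{j})J(\mu_{j}') \; .
$$
By (a) and (b) we have $\sum_{j}\mu_{j}=\mu$ and $\sum_{j}\mu_{j}'\leq\kappa\mu$. Summing over $j$ therefore gives
$$
J(\mu)\leq(1+\varepsilon)\,\kappa\,\max_{s\in K}\Delta(s)\,J(\mu) \; .
$$
For small $\varepsilon$ this contradicts (c).
\end{proof}

For finitely generated groups the potential is an explicit function, and it recovers the growth rate exactly.

\begin{prop}\label{propsharp}
Let $G$ be a discrete group with finite symmetric generating set $S\not\ni e$ and $\omega=\omega(S)>1$. For each $\lambda\in(1,\omega]$ there are functions $f_{s}:G\to[0,\infty)$, $s\in S$, whose sum $f$ satisfies
\begin{equation}\label{eqdiscrete}
f(e)=1 \; , \quad f(x)\leq(\lambda/\omega)^{|x|} \quad \text{ and } \quad \sum_{s\in S}f_{s}(xs^{-1})\leq\lambda^{-1}f(x)
\end{equation}
for all $x\in G$. Moreover, $\omega$ is the largest $\lambda$ for which some non-zero bounded $f\geq0$ satisfies
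\begin{equation}\label{eqexpand}
\sum_{x\in BS}f(x)\geq\lambda\sum_{x\in B}f(x) \quad \text{ for all finite $B\subseteq G$.}
\end{equation}
\end{prop}

\begin{proof}
With $\nu$ as in Proposition \ref{propharm}\eqref{harm2}, put
$$
f_{s}(x)=\lambda^{|x|}\,\nu\big(\gamma_{|x|}=x \text{ and } s_{|x|+1}=s\big) \; .
$$
Then $f(x)=\lambda^{|x|}\nu(\gamma_{|x|}=x)$, which gives the first two assertions in \eqref{eqdiscrete}. Since $|\gamma_{n}|=n$ almost surely, the sum in the third equals $\lambda^{-1}f(x)$ for $x\neq e$ and $0$ for $x=e$.

Summing the last inequality of \eqref{eqdiscrete} over $x\in BS$ gives \eqref{eqexpand}, so $\lambda=\omega$ occurs. Conversely, iterating \eqref{eqexpand} from $B=\{x\}$ gives $\lambda^{n}f(x)\leq\|f\|_{\infty}\,\#S^{n}$. Taking $x$ with $f(x)>0$ we get $\lambda\leq\omega$.
\end{proof}

\section{The fixed-point property for cones}
The next proposition is due to Monod for discrete groups \cite{M}, see also \cite{J}. We include a proof, which sums along an orbit.

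\begin{prop}\label{propsubexp}
A locally compact group of subexponential growth has the fixed-point property for cones.
\end{prop}

\begin{proof}
Consider a representation as in Definition \ref{deffpc}, with $\ell\in E'$ witnessing the cobounded type and with a non-zero $v\in C$ of bounded orbit. Replacing $\ell$ by a sum of translates which dominates $\pm\ell$, we may assume that $\ell\geq0$. In particular the positive functionals span $E'$. Some functional is non-zero on $v$, so after translating $v$ we may assume that $\ell(v)>0$.

Let $Q$ be a compact symmetric neighbourhood of $e$, let $|\cdot|_{Q}$ be the word length on $H=\bigcup_{n}Q^{n}$, and let $\varepsilon>0$. By the growth assumption $h\mapsto e^{-\varepsilon|h|_{Q}}$ is integrable on $H$. The functional
$$
E' \ni \eta\mapsto\int_{H}e^{-\varepsilon|h|_{Q}}\,\eta(hv)\dd m(h)
$$
is a pointwise limit of positive linear combinations of the vectors $hv$. By weak completeness it is given by a vector in $C$. The functional $\ell$ is strictly positive on this vector, so it has a multiple $w_{Q,\varepsilon} \in C$ with $\ell(w_{Q,\varepsilon})=1$. Left invariance of $m$ gives
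\begin{equation}\label{eqalmost}
e^{-\varepsilon}\eta(w_{Q,\varepsilon})\leq\eta(qw_{Q,\varepsilon})\leq e^{\varepsilon}\eta(w_{Q,\varepsilon}) \quad \text{ for $q\in Q$ and $\eta\geq0$.}
\end{equation}

Regard $(w_{Q,\varepsilon})$ as a net, with $Q$ increasing and $\varepsilon$ decreasing to $0$. If $\pm\eta\leq\sum_{i=1}^{r}g_{i}\ell$, then \eqref{eqalmost} gives $|\eta(w_{Q,\varepsilon})|\leq re^{\varepsilon}$ as soon as $Q$ contains the $g_{i}$. A universal subnet is therefore weakly Cauchy, and it converges to some $w\in C$ with $\ell(w)=1$. By \eqref{eqalmost} we have $\eta(gw)=\eta(w)$ for all $g \in G$ and all $\eta \geq 0$, so $w$ is fixed.
\end{proof}

Propositions \ref{propcompress}, \ref{propcone} and \ref{propsubexp} together answer the question from the introduction.

\begin{thm}\label{thmmain}
A locally compact group has the fixed-point property for cones if and only if it has subexponential growth.
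\end{thm}

Subexponential growth passes to finite direct products, so we also obtain the following. For discrete groups it was proved in \cite{M} under the assumption that one factor has subexponential growth.

\begin{cor}
The direct product of two locally compact groups with the fixed-point property for cones again has this property.
\end{cor}

The theorem has an elementary reformulation. A function $f\geq 0$ on a discrete group has the \emph{translate property} if $\sum_{i}c_{i}R_{t_{i}}f\geq0$ implies $\sum_{i}c_{i}\geq0$, for all finite families of $c_{i}\in\R$ and $t_{i}\in G$. Rosenblatt studied this property for indicator functions \cite{Ros}, and the extension argument below is his.

\begin{cor}\label{cortranslate}
A discrete group $G$ has subexponential growth if and only if every non-zero bounded function $f\geq0$ on $G$ has the translate property.
\end{cor}

\begin{proof}
For such an $f$ let $V_{f}$ be the space of real functions dominated in absolute value by a finite sum of right translates of $f$. As in Proposition \ref{propcone}, the positive functionals on $V_{f}$ carry a locally bounded representation of cobounded type. If $G$ has subexponential growth, there is thus an invariant positive functional $I$ with $I(f)=1$, and the translate property follows.

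Assume that $G$ has exponential growth. Functions on a subgroup can be extended by zero, so we may assume that $G$ has a finite symmetric generating set $S \not\ni e$.

Suppose first that $G$ is non-amenable, and let $p$ be the uniform probability on $S$. By Kesten's theorem \cite{K} the function $f=\sum_{n \geq 0}\lambda^{n}p^{*n}$ is bounded for some $\lambda>1$. Then $f-\lambda\sum_{s}p(s)R_{s}f=\delta_{e}\geq0$, while the coefficients add up to $1-\lambda<0$.

Suppose next that $G$ is amenable, and take $f$ from Proposition \ref{propsharp}. If $f$ has the translate property, then $\sum_{i}c_{i}R_{t_{i}}f\mapsto\sum_{i}c_{i}$ is a well defined positive functional on the span of the translates of $f$. By the M.~Riesz extension theorem its positive extensions to $V_{f}$ form a non-empty set, and this set is convex, compact and invariant. By amenability one extension $I$ is invariant. Now \eqref{eqdiscrete} gives
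$$
1=\sum_{s}I(f_{s})=I\Big(\sum_{s}R_{s^{-1}}f_{s}\Big)\leq\lambda^{-1} \; ,
$$
a contradiction.
\end{proof}

\section{Invariant tracial weights}
We next show that for finitely generated groups the failure of the fixed-point property can be seen in the cone of tracial weights on an AF-algebra. We first turn the potential into a cocycle.

\begin{prop}\label{propcantor}
Let $G$ be a finitely generated group of exponential growth. There are a finite symmetric generating set, a free action of $G$ on the Cantor set $X$, a cocycle $c:X\times G\to\Z$ and a point $x_{0}\in X$ such that
\begin{enumerate}
\item\label{cantor1} $c(x_{0},g)\leq-|g|$ for all $g\in G$, and
\item\label{cantor2} there is no $(\log2)$-conformal measure on $X$.
\end{enumerate}
The KMS spectrum of $c$ contains all sufficiently large $\beta$.
\end{prop}

\begin{proof}
Replacing a generating set by the non-trivial elements of a large ball, we may assume that $\omega(S)\geq16$. Take $f_{s}$ and $f$ from Proposition \ref{propsharp} with $\lambda=8$, so that $f(x)\leq2^{-|x|}$. Choose $L\in\N$ with $2^{-L}\,\#S\leq1/8$ and put
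$$
F(x)=\max_{y\in G}f(y)2^{-Ld(x,y)} \; .
$$
The maximum is attained because $f\leq1=f(e)$ and balls are finite. We have $F(e)=1$, $F\geq f$, $0<F(x)\leq2^{-|x|}$, and $F(xs)\leq2^{L}F(x)$ for $s\in S$.

Define functions $p_{s}:G\to[0,1]$ with $\sum_{s}p_{s}=1$ as follows. If $F(x)=f(x)$, put $p_{s}(x)=f_{s}(x)/f(x)$. Otherwise the maximum defining $F(x)$ is attained at some $y\neq x$. We then choose one $s \in S$ with $d(xs,y)<d(x,y)$ and put $p_{s}(x)=1$. For this $s$ we have $F(x)\leq2^{-L}F(xs)$. Treating the two kinds of points separately and using \eqref{eqdiscrete}, we get
$$
\sum_{s\in S}p_{s}(xs^{-1})F(xs^{-1})\leq\tfrac18f(x)+2^{-L}\,\#S\cdot F(x)\leq\tfrac14F(x) \; .
$$
Put $n(x)=\lfloor\log_{2}F(x)\rfloor$ and $c(x,t)=n(xt)-n(x)$. Then $|c(x,t)|\leq L|t|$ and $c(e,g)\leq-|g|$. Since $2^{n}\leq F\leq2\cdot2^{n}$, we obtain
\begin{equation}\label{eqps}
\sum_{s\in S}p_{s}(x)=1 \quad \text{ and } \quad \sum_{s\in S}p_{s}(xs^{-1})2^{c(x,s^{-1})}\leq\tfrac12 \; .
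\end{equation}

Choose a separable unital C$^{*}$-subalgebra of $\ell^{\infty}(G)$ which is generated by projections, is invariant under right translations, and contains all $p_{s}$ and all $c(\cdot,t)$. Its spectrum $X_{0}$ is a totally disconnected compact metrisable $G$-space in which the image of $G$ is dense. The functions $p_{s}$ and $c(\cdot,t)$ extend continuously to $X_{0}$, and by density the extensions satisfy the cocycle identity and \eqref{eqps}.

By \cite{HM} the group $G$ acts freely on a Cantor set $Z$. Put $X=X_{0}\times Z$ with the diagonal action, pull $p_{s}$ and $c$ back to $X$, and let $x_{0}$ be a point lying over $e$. Then \eqref{cantor1} holds. If $\eta$ were $(\log 2)$-conformal, then \eqref{eqconformal} and \eqref{eqps} would give
$$
1=\sum_{s \in S}\int_{X}p_{s}\dd\eta=\int_{X}\sum_{s \in S}p_{s}(xs^{-1})2^{c(x,s^{-1})}\dd\eta(x)\leq\tfrac12 \; ,
$$
which proves \eqref{cantor2}. Finally, for $\beta>\log\omega(S)$ the measure $\sum_{g}e^{\beta c(x_{0},g)}\delta_{x_{0}g}$ is finite by \eqref{cantor1}, and its normalisation is $\beta$-conformal by the cocycle identity.
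\end{proof}

\begin{thm}\label{thmtrace}
For a finitely generated group $G$ the following are equivalent.
\begin{enumerate}
\item\label{tr1} $G$ has subexponential growth.
\item\label{tr2} Whenever $\alpha$ is an action of $G$ on a C$^{*}$-algebra $A$ with a full projection $p$, and $A$ has a non-zero tracial weight $\tau$ with $\sup_{g}\tau(\alpha_{g}(p))<\infty$, then $A$ has a non-zero invariant tracial weight.
\item\label{tr3} Statement \eqref{tr2} holds for separable AF-algebras.
\item\label{tr4} The KMS spectrum of every cocycle over a free action of $G$ on the Cantor set is one of $\{0\}$, $[0,\infty)$, $(-\infty,0]$ and $\R$.
\end{enumerate}
\end{thm}

\begin{proof}
The implication \eqref{tr1}$\Rightarrow$\eqref{tr2} is in essence due to R{\o}rdam \cite{Ror}, and we recall the argument. The Pedersen ideal of $A$ is spanned by the elements $apb$ with $a,b\in A$. Its positive tracial functionals $\sigma$ form a weakly complete cone in the topology of pointwise convergence. They satisfy
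$$
|\sigma(aqb)|=|\sigma(qbaq)|\leq\|a\|\|b\|\sigma(q)
$$
for every projection $q \in A$. Taking $q=p$ shows that the representation of $G$ on this cone is of cobounded type, and taking $q=\alpha_{g}(p)$ shows that $\tau$ has a bounded orbit. So Proposition \ref{propsubexp} applies.

The implication \eqref{tr2}$\Rightarrow$\eqref{tr3} is trivial, \eqref{tr1}$\Rightarrow$\eqref{tr4} is Theorem \ref{thmCV}, and \eqref{tr4}$\Rightarrow$\eqref{tr1} follows from Proposition \ref{propcantor}.

To prove \eqref{tr3}$\Rightarrow$\eqref{tr1}, assume that $G$ has exponential growth and take $X$, $c$ and $x_{0}$ from Proposition \ref{propcantor}. The algebra $B=M_{2^{\infty}}\otimes\mathcal{K}$ has a non-zero tracial weight $\mathrm{Tr}$, unique up to a scalar, and an automorphism $\theta$ with $\mathrm{Tr}\circ\theta=2\,\mathrm{Tr}$. Fix a projection $q\in B$ with $\mathrm{Tr}(q)=1$. Then $A=C(X,B)$ is a separable AF-algebra with the full projection $p=1\otimes q$. The cocycle identity shows that
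$$
\alpha_{t}(a)(x)=\theta^{c(x,t)}\big(a(xt)\big)
$$
defines an action of $G$ on $A$. The tracial weight $\tau(a)=\mathrm{Tr}(a(x_{0}))$ satisfies $\tau(\alpha_{g}(p))=2^{c(x_{0},g)}\leq1$ for all $g$.

Suppose that $\sigma$ is a non-zero invariant tracial weight on $A$. Since $p$ is full we can normalise it so that $\sigma(p)=1$, and then $\varphi\mapsto\sigma(\varphi\otimes q)$ is a probability measure $\eta$ on $X$. Uniqueness of $\mathrm{Tr}$ gives $\sigma(1_{Y}\otimes q')=\eta(Y)\mathrm{Tr}(q')$ for every clopen $Y \subseteq X$ and every projection $q'\in B$. As $c(\cdot,t)$ is locally constant, it follows that
$$
\int_{X}\varphi\dd\eta=\sigma\big(\alpha_{t}(\varphi\otimes q)\big)=\int_{X}\varphi(xt)2^{c(x,t)}\dd\eta(x)
$$
for all locally constant $\varphi$, and hence for all $\varphi\in C(X)$. This contradicts Proposition \ref{propcantor}\eqref{cantor2}.
\end{proof}

\begin{remark}
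In the last example $A\rtimes_{r}G$ has no non-zero tracial weight at all, since $p$ is full in the crossed product and such a weight would restrict to a non-zero invariant tracial weight on $A$. The bounded orbit in \eqref{tr2} cannot be omitted, as the action of $\Z$ on $B$ generated by $\theta$ shows.
\end{remark}

\section{Supramenable groups}
In this section all groups are discrete. A group is \emph{supramenable} if each of its non-empty subsets has measure $1$ for some invariant finitely additive measure with values in $[0,\infty]$. By Tarski's theorem this fails exactly when some non-empty subset is paradoxical. Equivalently, as observed in \cite{KMR}, there are a finite set $K\subseteq G$ and an injective map $\psi:\{0,1\}^{*}\to G$ on the finite binary words with
\begin{equation}\label{eqtree}
\psi(v)^{-1}\psi(vi)\in K \quad \text{ for all words $v$ and $i=0,1$.}
\end{equation}
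Indeed, the image of such a map is paradoxical. Conversely, let $\sigma_{0},\sigma_{1}:Y\to Y$ be injective piecewise right translations with disjoint ranges. We then obtain $\psi$ by applying $\sigma_{0}\sigma_{0}$ and $\sigma_{0}\sigma_{1}$ repeatedly to a point of $\sigma_{1}(Y)$.

Proposition \ref{propharm} gives exponential decay as seen from the start of the path. We now show that supramenability fails exactly when one can have such decay after every possible history. The recursion used to find a binary subtree is a standard one for branching processes, see \cite{PD}.

\begin{thm}\label{thmsupra}
A group $G$ is not supramenable if and only if there are a finite set $K\subseteq G$, a probability measure $\nu$ on $K^{\N}$ and constants $M\geq1$ and $z \in (0,1)$ such that
\begin{equation}\label{eqcond}
\nu\big(\gamma_{j+n}=g \; \big| \; s_{1},\dots,s_{j}\big)\leq Mz^{n}
\end{equation}
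almost surely, for all $j,n\geq0$ and $g\in G$.
\end{thm}

\begin{proof}
Given $\psi$ as in \eqref{eqtree}, let $\nu$ be the distribution of the increments of $\psi$ along a uniformly random branch of the tree. Then \eqref{eqcond} holds with $M=1$ and $z=1/2$.

Assume conversely that \eqref{eqcond} holds. Multiply the increments together in blocks of length $k$. The new process satisfies \eqref{eqcond} with $Mz^{kn}\leq(Mz^{k})^{n}$ on the right for $n\geq1$, because conditioning on less information preserves the bound. We may therefore assume that $M=1$ and $z=1/225$.

We label each vertex $v$ of the rooted ternary tree by a random word $h(v)$ in the alphabet $K$. The root gets the empty word. Given $h(v)$, the labels of the three children of $v$ are obtained by appending three independent samples of the next increment under $\nu$, conditioned on the history $h(v)$. Let $\psi(v) \in G$ be the product of the letters of $h(v)$.

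Call $v$ \emph{bad} if $\psi(u)=\psi(w)$ for two distinct vertices $u,w$ whose last common ancestor is $v$. We allow one of them to be $v$ itself. Consider such a pair of vertices, with $u$ lying $n\geq1$ levels below $v$ and $w$ at most $n$ levels below $v$. Given $h(v)$ and $h(w)$, the word $h(u)$ is distributed as an $n$-step continuation of $h(v)$. So $\psi(u)=\psi(w)$ has conditional probability at most $z^{n}$. There are at most $2\cdot9^{n}$ such pairs, and hence
$$
\mathbb{P}\big(v \text{ is bad} \; \big| \; h(v)\big)\leq\sum_{n=1}^{\infty}2(9z)^{n}=\frac1{12} \; .
$$

Call $v$ \emph{$0$-robust} if it is not bad, and \emph{$(n+1)$-robust} if it is not bad and at least two of its children are $n$-robust. These conditions get stronger as $n$ grows. Let $q_{n}$ be the supremum, over all $v$ and all possible values of $h(v)$, of the conditional probability that $v$ is not $n$-robust. Given $h(v)$, the labelled subtrees of the three children are independent, so a union bound gives
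$$
q_{0}\leq\tfrac1{12} \quad \text{ and } \quad q_{n+1}\leq\tfrac1{12}+3q_{n}^{2} \; .
$$
By induction $q_{n}\leq1/6$ for all $n$. Hence, with probability at least $5/6$, the root is $n$-robust for every $n$.

A vertex which is $n$-robust for every $n$ has two children with the same property. We therefore find an infinite binary subtree without bad vertices. On this subtree $\psi$ is injective and satisfies \eqref{eqtree}, so $G$ is not supramenable.
\end{proof}

The advantage of \eqref{eqcond} over \eqref{eqtree} is that it tolerates subexponential errors.

\begin{cor}\label{corproduct}
Let $N$ be a normal subgroup of a group $G$ such that $\#(N\cap K^{n})$ grows subexponentially for every finite $K\subseteq G$. If $G/N$ is supramenable, then so is $G$. In particular, the direct product of a supramenable group and a group of subexponential growth is supramenable.
\end{cor}

\begin{proof}
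Suppose that $G$ is not supramenable, and take $\psi$ and a symmetric $K$ as in \eqref{eqtree}. Choose $M \geq 1$ with $\#(N\cap K^{2n})\leq M(3/2)^{n}$ for all $n$.

The $2^{n}$ vertices lying $n$ levels below a vertex $v$ have distinct images in $\psi(v)K^{n}$. At most $\#(N\cap K^{2n})$ of these images lie in any one coset of $N$. The increments of $\psi$ along a uniformly random branch, taken modulo $N$, therefore satisfy \eqref{eqcond} with $z=3/4$. By Theorem \ref{thmsupra} the group $G/N$ is not supramenable.

For a direct product, apply this with $N$ equal to the factor of subexponential growth.
\end{proof}

By Proposition \ref{propharm}, a discrete group has exponential growth exactly when \eqref{eqcond} can be achieved for $j=0$; the converse direction holds because $\gamma_{n}$ takes at most $\#K^{n}$ values. Rosenblatt's question on the growth of supramenable groups thus asks whether it can then be achieved for all $j$ at once. We do not know the answer.

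\end{document}
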